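\documentclass{amsart}
\usepackage{amssymb}

\newcommand{\mH}{\mathbb H}
\newcommand{\mR}{\mathbb R}
\newcommand{\mZ}{\mathbb Z}
\newcommand{\mQ}{\mathbb Q}
\newcommand{\G}{\Gamma}
\newcommand{\fp}{\mathfrak p}
\newcommand{\cO}{\mathcal O}
\newcommand{\cS}{\mathcal S}
\newcommand{\cT}{\mathcal T}
\newcommand{\cW}{\mathcal W}
\newcommand{\cV}{\mathcal V}
\newcommand{\cE}{\mathcal E}

\newtheorem{Thm}{Theorem}[section]
\newtheorem{Lem}[Thm]{Lemma}
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{Cor}[Thm]{Corollary}
\theoremstyle{definition}
\newtheorem*{Def}{Definition}
\newtheorem*{Question}{Question}
\theoremstyle{remark}
\newtheorem*{Rmk}{Remark}

\title{On hyperbolic manifolds without totally geodesic submanifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
For every $n\geq 3$, we construct infinitely many pairwise incommensurable closed hyperbolic $n$--manifolds containing no closed, immersed, totally geodesic submanifold of any dimension from $2$ to $n-1$. In these manifolds every geodesic plane is dense. They are obtained from arithmetic manifolds by cutting along a random system of bent hypersurfaces and regluing by rational reflections.
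\end{abstract}

\maketitle

\section{Introduction}

This paper concerns the existence of totally geodesic submanifolds in closed real hyperbolic manifolds. We begin with some conventions. Throughout, $n\geq 3$. A \emph{geodesic submanifold} of a closed hyperbolic $n$--manifold will mean a closed, immersed, totally geodesic submanifold of dimension at least $2$ and at most $n-1$. A \emph{plane} is a totally geodesic copy of $\mH^2$ in $\mH^n$. We write $k\subset\mR$ for a totally real number field other than $\mQ$, and $q$ for an \emph{admissible} quadratic form over $k$: it has signature $(n,1)$, and its other Galois conjugates are definite.

Geodesic submanifolds are the main source of homology classes in hyperbolic manifolds of high dimension, and Lafont and Schmidt \cite{LS} asked whether every class is represented by one. Such submanifolds are now known to be scarce outside the arithmetic case. Following work of Fisher--Lafont--Miller--Stover \cite{FLMS} on hybrids, Margulis--Mohammadi \cite{MM} (for $n=3$) and Bader--Fisher--Miller--Stover \cite{BFMS} showed that a nonarithmetic manifold has only finitely many maximal ones.

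A more basic question is whether there must be any at all. For $n=3$ the answer is no \cite{MR}. For $n\geq 4$, however, all the standard constructions produce geodesic submanifolds. Every arithmetic manifold contains some, and in even dimensions it contains hypersurfaces (see \cite{BBKS}). The nonarithmetic examples come from reflection groups, or from gluing pieces along totally geodesic hypersurfaces \cite{GP,A1,BT,BHW,Rai,GL}. To our knowledge, no closed hyperbolic manifold without geodesic submanifolds was known in any dimension $n\geq 4$, and none without geodesic hypersurfaces was known in any even dimension $n\geq4$. Our main result provides examples in all dimensions.

\begin{Thm}\label{main}
For every $n\geq 3$ and every admissible form $q$ of signature $(n,1)$ over $k$, there is a closed, connected, orientable hyperbolic $n$--manifold $N$, with $\pi_1(N)<O(q,k)$, which has no geodesic submanifolds. Manifolds obtained from different fields $k$ are incommensurable.
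\end{Thm}

Having no geodesic submanifolds is a commensurability invariant. Together with the theorem of Ratner and Shah on closures of planes, this gives:

\begin{Cor}\label{cor}
For every $n\geq 4$, there are infinitely many commensurability classes of closed hyperbolic $n$--manifolds in which the image of every plane is dense. None of them contains an arithmetic manifold, a reflection orbifold, or a manifold glued from pieces with totally geodesic boundary.
\end{Cor}

We construct $N$ by \emph{mutation}, an operation familiar in dimension three \cite{Ru}: one cuts an arithmetic manifold along hypersurfaces and reglues by symmetries of these hypersurfaces. In higher dimensions, regluing along totally geodesic hypersurfaces has been used, for instance by Chen \cite{Ch}, but such hypersurfaces survive the operation. Ours are bent, and they have to meet every plane. They are built with the help of our second result.

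\begin{Thm}\label{cross}
Let $M$ be a closed arithmetic hyperbolic $n$--manifold defined by $q$. For every $R>0$, some finite cover of $M$ contains at most $n^2$ closed, embedded, possibly disconnected, totally geodesic hypersurfaces, each with an embedded normal neighborhood of radius $R/2$, such that the image of every plane meets one of them transversally.
\end{Thm}

Note that the number of hypersurfaces does not depend on $R$. This is what makes our bent hypersurfaces uniformly quasiconvex, so that a plane has room to go around them. The regluing maps are reflections which are not integral at a prime $\fp$. A geodesic submanifold of $N$ would determine a rational tensor, whose $\fp$--adic norm changes from piece to piece and attains a maximum along the submanifold. We choose the hypersurfaces at random, in such a way that one can always increase this norm by moving inside a plane.

Some of the ingredients are borrowed. Invariant tensors over local fields play a central part in \cite{BFMS}. The idea of passing to a cover in which walls are compact, and then making random choices there, comes from Agol \cite{A2}. Lemma \ref{dihedral} is a version of the trivial wall projections of Haglund and Wise \cite{HW2}.

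Section 2 collects background material, and Theorem \ref{cross} is proved in Section 3. We choose the bent hypersurfaces in Section 4, and prove Theorem \ref{main} in Section 5. Section 6 returns to the question of Lafont and Schmidt and lists some open problems.

\section{Background}

Here we state the results from the literature that we rely on, and establish two elementary lemmas.

\subsection{Arithmetic lattices}

Let $\cO$ be the ring of integers of $k$, and let $G$ be the group of elements of $O(q,k)$ preserving the hyperboloid $\mH^n$. Fix a prime $\fp$ such that $q$ is isotropic over $k_\fp$ and
$$\G=\{\gamma\in G\cap GL_{n+1}(\cO) : \gamma\equiv 1 \bmod \fp\}$$
is torsion-free. All but finitely many primes will do. Then $\G$ is a cocompact lattice, and $G$ commensurates it. A hyperplane is \emph{rational} if it has a normal vector in $k^{n+1}$. The stabilizer in $\G$ of a rational hyperplane acts cocompactly on it, and its $\G$--orbit is locally finite.

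A family of subsets of $\mH^n$ is \emph{$R$--separated} if distinct members are at least $R$ apart. It is \emph{periodic} if it is a finite union of orbits of a finite index subgroup of $\G$. A hyperplane \emph{crosses} a plane, or a geodesic, if the two meet transversally.

\subsection{Finite covers}

Bergeron, Haglund and Wise \cite{BHW} proved that $\G$ is virtually compact special. We use two consequences.

\begin{Thm}\label{special}
Let $\G'$ have finite index in $\G$.
\begin{enumerate}
\item \textup{(Haglund--Wise \cite{HW1}, Minasyan \cite{Min})} Quasiconvex subgroups of $\G'$, and products of two such subgroups, are closed in the profinite topology.
\item \textup{(Wise \cite{W})} Let $Q_1,\dots,Q_t$ be a malnormal collection of quasiconvex subgroups of $\G'$. There are finite index subgroups $\dot Q_a\leq Q_a$ such that, for any finite index normal subgroups $Q_a'\lhd Q_a$ contained in $\dot Q_a$, some finite index normal subgroup $\G''\lhd\G'$ satisfies $\G''\cap Q_a=Q_a'$ for all $a$.
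\end{enumerate}
\end{Thm}

For (2), the malnormal special quotient theorem \cite{W,AGM} says that the quotient of $\G'$ by the normal closure of the $Q_a'$ is virtually special, hence residually finite. The finite groups $Q_a/Q_a'$ embed in this quotient by the Dehn filling theorem \cite{O,GM}.

We will use (1) in two standard ways \cite{Sc}. If $Q$ is quasiconvex, then any compact subset of $\mH^n/Q$ embeds in $\mH^n/\G''$ for some finite index subgroup $\G''\supset Q$. If moreover $Q$ acts cocompactly on a closed set $w$, then for each $R$ there is a finite index normal subgroup whose elements outside $Q$ move $w$ at least $R$ away from itself.

\subsection{Closures of planes}

Given a cocompact lattice, we call a totally geodesic subspace of $\mH^n$ \emph{cocompact} if its stabilizer acts cocompactly on it. We allow $\mH^n$ itself.

\begin{Thm}[Ratner \cite{Rat}, Shah \cite{Sh}, Mozes--Shah \cite{MS}]\label{ratner}
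Let $\cE$ be a closed set of planes, invariant under a cocompact lattice. Then there is a family $\cV$ of cocompact subspaces of dimension $\geq 2$, forming finitely many orbits, such that $\cE$ is the set of planes contained in members of $\cV$.
\end{Thm}

We recall why the number of orbits is finite. By \cite{Rat,Sh}, the orbit closure of a plane consists of all planes in the translates of one cocompact subspace. Let $\cV$ consist of the maximal cocompact subspaces all of whose planes lie in $\cE$. Suppose that $V_1,V_2,\dots\in\cV$ are inequivalent, and pick a plane $P_i\subset V_i$ lying in no smaller cocompact subspace. Let $\mu_i$ be the homogeneous measure on the corresponding orbit closure in the frame bundle. By \cite{MS}, a subsequence converges to a homogeneous measure $\mu$, and the support of $\mu_i$ lies in a small translate of the support of $\mu$. The latter determines a cocompact subspace $V$ with all its planes in $\cE$. So $P_i$ lies at bounded distance from a translate of $V$, hence inside it. By maximality $V_i$ is a translate of $V$, a contradiction.

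\subsection{Shadows}

The \emph{shadow} of a closed set $Z\subset\mH^n$ from a point $x\notin Z$ is the set of unit vectors at $x$ whose rays meet $Z$. If $Z$ is convex and at distance $d$ from $x$, its shadow lies within angle $2e^{-d}$ of the direction of the nearest point of $Z$.

\begin{Def}
A closed set $Z$ is \emph{$\lambda$--narrow} if its shadow from every $x\notin Z$ has angular diameter at most $\lambda e^{-d(x,Z)}$.
\end{Def}

Note that a geodesic segment with endpoints in such a set stays within $\log\lambda$ of it. In particular, narrow sets are quasiconvex.

\begin{Lem}\label{narrow}
Suppose that $Z$ is a connected union of closed convex sets, taken from $t$ families each of which is $10t$--separated. Then $Z$ is $(5t+1)$--narrow.
\end{Lem}

\begin{proof}
Put $\lambda=5t+1$. It suffices to treat a finite chain of distinct members, in which consecutive members intersect. We induct on its length. Let $d$ be the distance from $x$ to the chain, and call a member \emph{large} if it comes within $d+\log\lambda$ of $x$. The shadow of a large member has diameter at most $4e^{-d}$. By induction, the shadow of a run of other members has diameter at most $e^{-d}$.

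Suppose there are more than $t$ large members. Two of the first $t+1$ belong to the same family, and their nearest points are seen from $x$ at an angle of at most $5(t+1)e^{-d}$. These points are therefore at distance at most
$$2\log\lambda+5(t+1)e^{-d}\sinh d<10t,$$
which is impossible. So there are at most $t$ large members, and the whole shadow has diameter at most $4te^{-d}+(t+1)e^{-d}=\lambda e^{-d}$.
\end{proof}

We also record a consequence of the law of cosines. If segments of lengths $a$ and $b$ leave a point at an angle of at least $\theta$, then the distance between their other endpoints is at least
\begin{equation}\label{cos}
a+b-\kappa(\theta),\qquad\text{where }\kappa(\theta)=\log\bigl(2/\sin^2(\theta/2)\bigr).
\end{equation}

\subsection{Reflections at a finite place}

Let $E$ be the space of traceless endomorphisms of $k^{n+1}$ which are self-adjoint for $q$. The orthogonal group acts on it by conjugation, written $g\cdot\xi$. Let $\|\xi\|$ be the largest $\fp$--adic absolute value of an entry of $\xi$. This norm is invariant under conjugation by $\mathcal K=GL_{n+1}(\cO_\fp)$, and in particular under $\G$.

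\begin{Lem}\label{padic}
There are reflections $\tau_1,\dots,\tau_f\in O(q,k_\fp)$ such that every nonzero $\xi\in E\otimes k_\fp$ satisfies $\|\tau_i\cdot\xi\|>\|\xi\|$ for some $i$.
\end{Lem}

\begin{proof}
The quadratic form $\langle\xi v,v\rangle$ is not a multiple of $q$, so it is nonzero at some isotropic vector $v_0$. For $q(v)\neq0$, let $p_v$ be the orthogonal projection onto $v$. The reflection $1-2p_v$ sends $\xi$ to
$$\xi-2p_v\xi-2\xi p_v+4\frac{\langle\xi v,v\rangle}{q(v)}\,p_v .$$
As $v\to v_0$, the last term has norm comparable to $|q(v)|^{-2}$, while the others are $O(|q(v)|^{-1})$. Hence some reflection increases the norm of $\xi$. The lemma follows by compactness of $\{\|\xi\|=1\}$.
\end{proof}

We say that a reflection $\tau\in G$ has \emph{type $i$} if $\tau\in\mathcal K\tau_i$. In that case $\|\tau\cdot\xi\|=\|\tau_i\cdot\xi\|$ for all $\xi$. Since $k$ is dense in $\mR\times k_\fp$, the mirrors of reflections of type $i$ are dense among all hyperplanes. Conjugation by the finite index subgroup $\G\cap\bigcap_i\tau_i\mathcal K\tau_i$ preserves types.

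\section{Crossing every plane}

This section is devoted to Theorem \ref{cross}. The first step is to find a cover which unwraps a given closed geodesic without unwrapping any lift of some given hypersurfaces.

\begin{Lem}\label{dihedral}
Let $\cT$ be a finite union of $\G$--orbits of rational hyperplanes. Let $g\in\G$ be a nontrivial element whose axis $A$ lies in no member of $\cT$. Then there is a finite index subgroup $\G'\leq\G$ and a homomorphism $\G'\to\mZ$ which is nonzero on a power of $g$, and vanishes on the stabilizer in $\G'$ of each member of $\cT$.
\end{Lem}

\begin{proof}
Recall that there are universal constants $\ell_0,\delta$ with the following property. Consider a broken geodesic with angles at least $\pi/3$, whose segments other than the first and last have length at least $\ell_0$. Then it is a uniform quasigeodesic, it has distinct endpoints, and it lies within $\delta$ of the geodesic joining them.

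Only finitely many $\langle g\rangle$--orbits in $\cT$ come within $\delta$ of $A$. If some $T\in\cT$ stayed within $\delta$ of a ray of $A$, then by local finiteness a power of $g$ would preserve $T$, forcing $A\subset T$. So there is an $\ell\geq\ell_0$ such that no segment of $A$ of length $\ell$ lies within $\delta$ of a member of $\cT$.

Choose rational hyperplanes $H_1,H_2$ crossing $A$ at angles of at least $\pi/3$, in points $a_1,a_2$ at least $\ell$ apart. Let $h$ be a power of $g$ translating by at least $d(a_1,a_2)+\ell$. Let $\Lambda_i$ be a finite index subgroup of the stabilizer of $H_i$ whose nontrivial elements move $a_i$ by at least $\ell$. Form a compact space $Z$ by attaching $H_1/\Lambda_1$ and $H_2/\Lambda_2$ to the circle $A/\langle h\rangle$ at the images of $a_1$ and $a_2$.

Geodesics in the universal cover $\tilde Z$ develop to broken geodesics of the above kind. So $\tilde Z$ embeds in $\mH^n$, the group $Q=\langle h,\Lambda_1,\Lambda_2\rangle$ is quasiconvex, and $Z$ embeds in $\mH^n/Q$. A geodesic of $\tilde Z$ from $QH_1$ to $QH_2$ contains a segment of length $\ell$ in a translate of $A$. As hyperplanes are convex, no member of $\cT$ meets both $QH_1$ and $QH_2$.

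The members of $\cT$ meeting $H_i$ form finitely many $\Lambda_i$--orbits. Suppose that $T$ meets $H_1$ and $\gamma T$ meets $H_2$, with $\gamma\in\G$. Then $\gamma\notin Q\,\mathrm{Stab}(T)$, and this product is closed in the profinite topology. By Theorem \ref{special}(1), we can thus find a finite index subgroup $\G''\supset Q$ such that $Z$ embeds in $\mH^n/\G''$, and no member of $\cT$ meets both $\G''H_1$ and $\G''H_2$.

Recording how a loop crosses the two disjoint hypersurfaces $H_i/\Lambda_i$ defines a homomorphism $\G''\to\mZ/2*\mZ/2$. It sends $h$ to an element of infinite order. It sends the stabilizer of each member of $\cT$ into a conjugate of a factor. We take for $\G'$ the preimage of the infinite cyclic subgroup of index two.
\end{proof}

\begin{Lem}\label{one}
Let $\mathcal A$ be a finite union of $\G$--orbits of axes, and $\cT$ a finite union of $\G$--orbits of rational hyperplanes. Assume that each axis in $\mathcal A$ is crossed by a member of $\cT$, and is contained in none. Then for every $R$, there is a periodic $R$--separated subfamily of $\cT$ crossing every axis in $\mathcal A$.
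\end{Lem}

\begin{proof}
Apply Lemma \ref{dihedral} to one axis from each orbit. Let $\G'\lhd\G$ be a finite index subgroup contained in all the resulting subgroups, and such that each $\G'$--orbit in $\cT$ is $R$--separated. Let $A_b$ run over the finitely many $\G'$--orbits in $\mathcal A$. Choose $T_b\in\cT$ crossing $A_b$, and a nontrivial $g_b\in\G'$ with axis $A_b$.

The homomorphisms $\G'\to\mQ$ which vanish on the stabilizers of all members of $\cT$ form a $\G$--invariant vector space. For each $b$, one of them is nonzero on $g_b$. A generic one, suitably scaled, is therefore a surjection $\chi\colon\G'\to\mZ$ with $\chi(g_b)\neq0$ for all $b$. Pick a continuous function $u$ on $\mH^n$ with $u(\gamma x)=u(x)+\chi(\gamma)$. There is a $D$ such that $|u|\leq D$ on the $R$--neighborhood of each $T_b$.

For each $b$ and each residue $c$ modulo $\chi(g_b)$, choose an integer $m_{b,c}$ in that residue class. Do this so that all these integers are more than $2D$ apart. Then choose $m$ so large that they remain more than $2D$ apart modulo $m$. Consider the periodic family
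$$\{\gamma T_b : \gamma\in\G',\ \chi(\gamma)\equiv m_{b,c}\bmod m\ \text{ for some }c\}.$$
Members with the same index $b$ lie in one $\G'$--orbit. For members with different indices, $u$ takes disjoint sets of values on their $R$--neighborhoods. So the family is $R$--separated. Finally, the axis $\gamma A_b$ is crossed by all the hyperplanes $\gamma g_b^jT_b$, and for suitable $j$ and $c$ we have $\chi(\gamma g_b^j)=m_{b,c}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{cross}]
It is enough to find at most $n^2$ periodic $R$--separated families of rational hyperplanes which together cross every plane. We add families in rounds, starting with none. At any stage, the uncrossed planes form a closed set which is invariant under a finite index subgroup of $\G$. Let $\cV$ be the family of subspaces given by Theorem \ref{ratner}. We will lower the maximal dimension of a member of $\cV$ by adding $n+1$ families.

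Each member of $\cV$ contains the axis of an element of $\G$, and we can choose these axes from finitely many $\G$--orbits. For such an axis $A$, the vectors of $\cO^{n+1}$ orthogonal to $A$ form a proper direct summand. Its reduction modulo $\fp$ therefore misses some standard basis vector $e_i$. This means that no hyperplane with an integral normal vector congruent to $e_i$ contains $A$.

The set of hyperplanes with such a normal vector is $\G$--invariant, and it is dense among all hyperplanes. So we may sort the orbits of axes according to the index $i$, and apply Lemma \ref{one} to each of the $n+1$ classes. The resulting families cross an axis, and hence a plane, in every member of $\cV$.

Now suppose that all planes of a subspace remain uncrossed. Since $\cV$ is countable, the subspace lies in a single member of $\cV$, and it cannot be equal to that member. So the maximal dimension has dropped. After at most $n-1$ rounds every plane is crossed, and we have used at most $n^2-1$ families.
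\end{proof}

\section{Choosing the walls}

We now select the hypersurfaces along which to cut. The outcome is Proposition \ref{system}. Let us fix the constants
$$s=n^2,\qquad\lambda=10s+6,\qquad\alpha=\frac1{10s+10}.$$
Choose $r$ with $\lambda e^{1-r}\leq\alpha$ and $r\geq\kappa(\alpha)+3$. Then choose $R\geq\max(20s+10,21r)$ so large that, on a circle of radius $R/4$ in $\mH^2$, the points within $r$ of any given line subtend a total angle smaller than $\pi/s$.

Let $\cS_1,\dots,\cS_s$ be periodic $R$--separated families of rational hyperplanes which together cross every plane; some of them may be empty. Write $\cS$ for their union. If $H\in\cS_j$ crosses a plane $P$, we call the line $H\cap P$ a \emph{$j$--trace} in $P$.

\begin{Lem}\label{sector}
There is a $\rho\geq R$ with the following property. Let $y$ be a point of a plane $P$, and $I$ an arc of length $\alpha$ of directions in $P$ at $y$. Then there is a segment $[y,y']$, with direction in $I$ and length in $[r,\rho]$, such that $y'$ is at least $r$ from every trace. If $y$ lies on no trace, the segment crosses at least one trace.
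\end{Lem}

\begin{proof}
Crossing is an open condition, and pointed planes form a compact space modulo any finite index subgroup of $\G$. So there is a $\rho_0$ such that every disc of radius $\rho_0$ in every plane meets a trace. Within a bounded distance of $y$, the sector over $I$ contains a disc of radius $\rho_0+R/4$ which is at least $r$ from $y$. Take a trace, and a point $p$ on it within $\rho_0$ of the center of this disc. The trace cuts the circle of radius $R/4$ about $p$ into halves; consider a half which is not on the side of $y$. At most $s$ traces come within $r$ of this circle. By the choice of $R$, our half contains a point $y'$ at least $r$ from all of them.
\end{proof}

Next, we use $\cS$ to map $\mH^n$ to a product of locally finite trees. Color the complementary regions of each $\cS_j$ alternately black and white. Choose a finite index subgroup $\G_1\leq\G$ such that:
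\begin{itemize}
\item $\G_1$ preserves each $\cS_j$ and its coloring,
\item each $\G_1$--orbit in $\cS$ is $4\rho$--separated, and
\item conjugation by $\G_1$ preserves the types of reflections.
\end{itemize}
The quotient by $\G_1$ of the tree dual to $\cS_j$ is a finite graph without loops, whose edges are the $\G_1$--orbits in $\cS_j$. Let $X_j$ be its universal cover, and $F_j$ its fundamental group. The dual tree maps to $X_j$, equivariantly with respect to a homomorphism $\G_1\to F_j$.

Let $X$ be the product of the vertex sets of the $X_j$, with the $\ell^1$ metric. Its elements will be called \emph{positions}. The group $F=\prod F_j$ acts freely on $X$, and we have a homomorphism $\psi\colon\G_1\to F$. Assigning to a point the regions containing it gives a $\psi$--equivariant map
$$\sigma\colon\mH^n\to X.$$
Here a point on a hyperplane is assigned to the adjacent black region. Inside a plane, the $j$th coordinate of $\sigma$ changes only across $j$--traces, where it moves along an edge. We fix an integer $C\geq2s$ such that $d(\sigma x,\sigma y)\leq C$ whenever $d(x,y)\leq10\rho$.

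The following lemma says that a plane reaches exponentially many positions, even if it has to avoid a separated family of narrow obstacles.

\begin{Lem}\label{branch}
Let $\cW$ be a $4\rho$--separated family of $\lambda$--narrow sets. Let $y_0$ be a point of a plane $P$, at least $r-1$ from each of these sets. Then there is a segment $[y_0,y_1]$ in $P$, followed by an infinite binary tree of segments in $P$ rooted at $y_1$, such that along every branch $y_0y_1y_2\cdots$:
\begin{enumerate}
\item the segments have length in $[r,\rho]$, and stay at least $2$ from every member of $\cW$;
\item seen from $y_i$, the earlier part of the branch lies within angle $1/2$ of the direction of $y_{i-1}$;
\item from $y_1$ on, no coordinate of $\sigma$ backtracks, and $\sigma$ changes along every segment.
\end{enumerate}
Moreover, two vertices of the tree have different positions unless one descends from the other.
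\end{Lem}

\begin{proof}
We construct the tree inductively, keeping each vertex other than $y_0$ at least $r$ from all traces and from all members of $\cW$. Suppose that we have reached $y_i$ with $i\geq1$. We list the \emph{obstacles} at $y_i$. The first is the member of $\cW$ within $\rho+r$ of $y_i$, if there is one; there cannot be two. Next, for each $j$, consider the last $j$--trace crossed since $y_1$, if any. At most one hyperplane in the corresponding $\G_1$--orbit comes within $\rho$ of $y_i$, and its trace is also an obstacle. There are at most $s+1$ obstacles, and each has a shadow of diameter at most $\alpha$.

Within angle $1/2$ of the forward direction, take $2s+2$ arcs of length $\alpha$, separated by gaps of length $4\alpha$. The shadow of an obstacle comes within $\alpha$ of at most one arc, so at least $s+1$ arcs remain. Apply Lemma \ref{sector} to each of them. By \eqref{cos}, the resulting segments satisfy (1), and they end at least $r$ from every member of $\cW$. They also satisfy (3). Indeed, they avoid the obstacles, and distinct $j$--traces within $\rho$ of $y_i$ correspond to distinct edges of the quotient graph.

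Two of these segments cross $j$--traces for the same $j$, and we take their endpoints as the children of $y_i$. A trace has a shadow of diameter at most $\alpha$, so no trace is crossed by both segments. They therefore leave the current vertex of $X_j$ along different edges. By (3), their descendants never share a position.

For (2), the inductive hypothesis puts the part of the branch before $y_i$ in the half-space behind $y_i$ whose boundary is orthogonal to $[y_i,y_{i+1}]$. From $y_{i+1}$, this half-space is seen within angle $2e^{-r}<1/2$ of the direction of $y_i$. Finally, the segment $[y_0,y_1]$ is chosen in the same way, with only the first obstacle to avoid.
\end{proof}

Taking $\cW$ empty, we see in particular that $\sigma$ is unbounded on every plane. We now produce a supply of symmetric hypersurfaces on which $\sigma$ is bounded.

\begin{Lem}\label{cand}
There is a set of \emph{candidates} $(w,\tau,z,i)$, forming finitely many $\G_1$--orbits, with the following properties.
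\begin{enumerate}
\item The \emph{wall} $w$ is a co-oriented boundary component of a convex polyhedron, and it is $\lambda$--narrow. The element $\tau\in G$ is a reflection of type $i$ preserving $w$ and its co-orientation.
\item There is a finite index subgroup $\G_w\leq\G_1$, normalized by $\tau$, in which the stabilizer of $w$ acts cocompactly on $w$.
\item The point $z$ lies on $w$, and $w$ coincides with a hyperplane $H$ in the ball of radius $10r$ about $z$. The set $\sigma(w)$ lies within $C$ of $\sigma(z)$.
\item For every $i$ and every segment of length $4r$, some candidate of type $i$ is \emph{adapted} to the segment. This means that $z$ is within $1$ of the midpoint, and the endpoints lie on opposite sides of $H$, at distance more than $2r-1$ from it.
\end{enumerate}
\end{Lem}

\begin{proof}
Being adapted is an open condition on the segment. By compactness, it suffices to construct a candidate of type $i$ adapted to one given segment. Choose a reflection $\tau$ of type $i$ whose mirror is very close to a hyperplane containing the segment. Choose a rational hyperplane $H$, orthogonal to the mirror and very close to the perpendicular bisector of the segment. Let $z$ be a point near the midpoint which lies on both $H$ and the mirror.

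At most one member of each $\cS_j$ comes within $10r$ of $z$. Delete the $\G_1$--orbits of these hyperplanes from $\cS$, and call the remaining family $\cS'$. Choose a finite index subgroup $\G_w\leq\G_1$, normalized by $\tau$, such that $\G_wH$ is $R$--separated. The arrangement
$$\cS'\cup\tau\cS'\cup\G_wH$$
is locally finite, and invariant under $\G_w$ and $\tau$. It is a union of $2s+1$ families, each $R$--separated, and $H$ is its only member within $10r$ of $z$.

Let $B$ be the closure of one of the two complementary regions adjacent to $z$. Let $w$ be the component of $\partial B$ through $z$, co-oriented towards $B$. Since $\tau$ fixes $z$ and preserves each side of $H$, it preserves $B$ and $w$. Lemma \ref{narrow}, applied to the faces of $w$, shows that $w$ is $\lambda$--narrow. The $\G_w$--translates of $w$ form a locally finite family, which gives (2).

Finally, $w$ lies in the closure of the complementary region of $\cS'$ containing $z$. This region meets at most one $\G_1$--orbit from $\cS_j$. As the quotient graph has no loops, the $j$th coordinate of $\sigma$ stays within a single edge on the region. So $\sigma(w)$ lies within $2s$ of $\sigma(z)$.
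\end{proof}

We call $\sigma(z)$ the position of the candidate. By (3), a wall passing within $10\rho$ of a point $y$ has its position within $2C$ of $\sigma(y)$. Likewise, walls whose positions are more than $3C$ apart are at least $4\rho$ apart.

Using separability, choose a finite index subgroup $\G_2\lhd\G_1$, contained in all the $\G_w$, with the following property. Each element of $\G_2$ either preserves a given co-oriented wall, or moves it at least $(10C+4)\rho$ away from itself.

\begin{Prop}\label{system}
There is a finite index subgroup $\G_3\leq\G_2$, and a $\G_3$--invariant set of candidates whose walls form a $4\rho$--separated family $\cW$, such that:
\begin{enumerate}
\item candidates in the set which have the same wall are $\G_3$--equivalent, so each member of $\cW$ has a type;
\item for every plane $P$, every $x\in P$ at least $r$ from all members of $\cW$, and every $i$, there is a path in $P$ from $x$ which meets no member of $\cW$ until it crosses a wall $w\in\cW$ of type $i$. After that, the path stays within $3r$ of $w$ without meeting it again, and it ends at least $r$ from $w$.
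\end{enumerate}
\end{Prop}

\begin{proof}
Let $K$ be a large integer. All constants in this proof, including implicit ones, are independent of $K$. Embedding each $F_j$ in $SL_2(\mZ)$ and taking congruence subgroups, we obtain a normal subgroup $F'\lhd F$ of index $e^{O(K)}$ whose nontrivial elements move every position by more than $4K$. Put
$$\G_3=\G_2\cap\psi^{-1}(F'),\qquad\Delta=\G_2\cap\ker\psi .$$
Then $\G_3$ has index $e^{O(K)}$ in $\G$, and the stabilizer in $\G_3$ of any position is $\Delta$. The candidates with a given position form a bounded number of $\Delta$--orbits, because $\Delta$ has finite index in $\ker\psi$.

For one position in each $\G_3$--orbit, choose either one of these $\Delta$--orbits or nothing, uniformly and independently at random. Extend the choices equivariantly. Within any ball of radius $2K$ in $X$, the choices are independent. We \emph{keep} the candidates chosen at a position if nothing was chosen at any other position within $3C$ of it. The walls of the kept candidates form a $4\rho$--separated family $\cW$, and (1) holds. We will show that (2) holds with positive probability.

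Fix a pointed plane $(P,x)$ and a type $i$. Call them \emph{successful} if either $x$ is less than $r-1$ from some member of $\cW$, or there is a path in $P$ of length at most $2\rho K$ with the following description. It runs from $x$ to a point $y$ while staying at least $2$ from all members of $\cW$. It then follows a segment of length $4r$ to which a kept candidate of type $i$ is adapted. We claim that, for some $\epsilon>0$ and all large $K$, the probability of failure is at most
\begin{equation}\label{prob}
\exp\bigl(-\epsilon\,2^{K/C}\bigr).
\end{equation}

Put $o=\sigma(x)$, and condition on the choices at the positions within $K$ of $o$. We call these positions \emph{exposed}. Let $\cW_0$ be the family we would obtain if nothing were chosen at all the other positions. It is $4\rho$--separated, and it contains every member of $\cW$ with exposed position. Near $x$ it agrees with $\cW$, so we may assume that $x$ is at least $r-1$ from its members.

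Apply Lemma \ref{branch} to $\cW_0$, with $y_0=x$. Stop each branch at its first vertex $y$ with $d(o,\sigma y)>K+5C$. Since each segment changes the position by at most $C$, there are at least $2^{K/C-1}$ terminal vertices, and they have distinct positions. By Lemma \ref{branch}(3), each stopped branch has at most $K+7C+1$ segments. Balls of a fixed radius in $X$ have bounded cardinality. So we can select a definite proportion of the terminal vertices so that their positions are pairwise more than $24C$ apart.

For a selected vertex $y$, prolong the last segment of its branch by $4r$, and pick a candidate $(w,\tau,z,i)$ adapted to the prolongation. Its position is within $C$ of $\sigma(y)$, so all positions within $3C$ of it are unexposed. Consider the following event: the $\Delta$--orbit of this candidate is chosen at $\sigma(z)$, and nothing is chosen at the other unexposed positions within $12C$ of $\sigma(y)$. These events are independent for the different selected vertices, and their probabilities are bounded below. To prove \eqref{prob}, it remains to check that each of them implies success.

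When the event occurs, our candidate is kept. The branch from $x$ to $y$ stays at least $2$ from the members of $\cW$ with exposed position, since these belong to $\cW_0$. Suppose that a member $w'$ with unexposed position comes within $2$ of a point $y'$ of the branch. Then $d(o,\sigma y')>K-2C$, so
$$d(\sigma y_1,\sigma y')>K-3C,\qquad\text{while}\qquad d(\sigma y_1,\sigma y)\leq K+7C .$$
By Lemma \ref{branch}(3), we have $d(\sigma y',\sigma y)\leq10C$, and $y'$ lies on one of the last $10C+1$ segments. The first fact puts the position of $w'$ within $12C$ of $\sigma(y)$, so $w'$ is a $\Delta$--translate of $w$. The second puts $w'$ within $(10C+3)\rho$ of $z$, so $w'=w$ by the choice of $\G_2$.

However, $d(y,w)>2r-1$, and the shadow of $w$ from $y$ lies within $\alpha$ of the forward direction. By Lemma \ref{branch}(2) and \eqref{cos}, the whole branch stays at least $2r-1-\kappa(\alpha)>2$ from $w$. So no such $w'$ exists, and \eqref{prob} is proved.

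To finish, we discretize the space of pointed planes. Since $\G_3$ has index $e^{O(K)}$, there is a list of $e^{O(K)}$ pointed planes with the following property. Up to $\G_3$, every pointed plane is the image of some $(P,x)$ in the list under an isometry which moves each point within $2\rho K$ of $x$ by less than $1/2$. For large $K$, the estimate \eqref{prob} shows that with positive probability, every pointed plane in the list is successful for every type.

In that case, the images of the successful paths under these isometries are the paths required in (2). Indeed, the final segment stays in the ball of radius $2r+2$ about $z$. There the only member of $\cW$ is $w$, which coincides with $H$. The endpoints of the segment remain on opposite sides of $H$, more than $2r-3/2$ from it.
\end{proof}

\section{Mutation along the walls}

We can now build the manifolds, and show that they have no geodesic submanifolds.

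\begin{proof}[Proof of Theorem \ref{main}]
Take $\G_3$ and $\cW$ from Proposition \ref{system}. Our first task is to find a cover in which the reflections act on the walls. The stabilizer $Q_w<\G_3$ of a wall $w\in\cW$ acts cocompactly on the narrow set $w$, so it is quasiconvex. The axis of a nontrivial element of $Q_w$ lies within $\log\lambda$ of $w$. Since $\cW$ is $4\rho$--separated, the stabilizers of distinct walls intersect trivially. So the stabilizers of representatives of the finitely many $\G_3$--orbits in $\cW$ form a malnormal collection.

For a representative $w$, pick a kept candidate with this wall, and let $\tau$ be its reflection. The stabilizer of the co-oriented wall $w$ in the discrete group $\G_w\langle\tau\rangle$ contains $\tau$, and contains $Q_w$ with finite index. Hence every finite index subgroup of $Q_w$ contains a finite index subgroup normalized by both $Q_w$ and $\tau$. Theorem \ref{special}(2) now provides a finite index subgroup $\G'\lhd\G_3$ such that $\G'\cap Q_w$ is normalized by $\tau$, for each representative $w$. Conjugating by $\G_3$, we obtain for every $w\in\cW$ a reflection $\tau_w$ of the same type as $w$. It preserves $w$ and its two sides, and it normalizes $Q_w'=\G'\cap Q_w$. We choose these reflections equivariantly under $\G'$, up to multiplication by $Q_w'$.

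In $M'=\mH^n/\G'$, the walls project to finitely many disjoint, closed, two-sided hypersurfaces. Let $U_w$ be the open $1$--neighborhood of $w$, and $U_w^\pm$ its parts on the two sides of $w$. Then $U_w/Q_w'$ embeds in $M'$, and $\tau_w$ acts on it isometrically. Remove the hypersurfaces from $M'$. For each of them, glue $U_w/Q'_w$ back in, attaching $U_w^-$ by the inclusion and $U_w^+$ by $\tau_w$. The result is a closed hyperbolic manifold. Let $N$ be one of its components.

Let us describe the universal cover $\tilde N\cong\mH^n$. We refer to the lifts of the reglued hypersurfaces as \emph{seams}, and to the components of their complement as \emph{pieces}. Observe that a local isometry from a connected open subset of $\mH^n$ to $N$ lifts to a global isometry, since loops in the subset have trivial holonomy. We apply this to the sets $U_w$, and to the components of the complement of the walls. It follows that each piece $Z$ has a \emph{chart}. This is an isometry $c$ which carries $Z$ onto a component of the complement of the walls, and which induces the identification of the image of $Z$ in $N$ with a part of $M'$. Charts have the following properties:
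\begin{itemize}
\item The chart of a piece is unique up to left multiplication by $\G'$.
\item The seams bounding $Z$ are the sets $c^{-1}w$, where $w$ is a wall bounding $cZ$. The piece on the other side of $c^{-1}w$ has chart $\tau_wc$.
\item If $\gamma\in\pi_1(N)$, then $c\gamma^{-1}$ is a chart for $\gamma Z$.
\end{itemize}
In particular, the seams are $4\rho$--separated. If we normalize so that one chart is the identity, then all charts lie in $G$, and hence $\pi_1(N)<G$.

Now suppose that $N$ has a geodesic submanifold. Let $\tilde Y\subset\tilde N$ be a lift, and $\Lambda<\pi_1(N)$ its stabilizer. The orthogonal projection of $\mR^{n+1}$ onto the span of $\tilde Y$ is not a scalar, and it commutes with $\Lambda$. Its traceless part is thus a nonzero $\Lambda$--invariant vector in $E\otimes_k\mR$. As $\Lambda$ consists of matrices over $k$, there is also a nonzero $\Lambda$--invariant vector $\xi\in E$. For a piece $Z$ with chart $c$, put
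$$h(Z)=\|c\cdot\xi\| .$$
This does not depend on the chart, and it is $\Lambda$--invariant. Since $\Lambda$ acts cocompactly on $\tilde Y$, the function $h$ takes only finitely many values on the pieces meeting $\tilde Y$.

Call a point of $\tilde Y$ \emph{deep} if it is at least $r$ from every seam. Deep points exist. Otherwise a plane in $\tilde Y$ would lie in the $r$--neighborhood of a single seam, and so some plane would lie in the $r$--neighborhood of a wall. This is impossible, because $\sigma$ is bounded on such a neighborhood and unbounded on every plane.

Among the pieces containing a deep point, choose a piece $Z$ for which $h(Z)$ is largest. Let $c$ be its chart, $x\in Z$ a deep point, and $P\subset\tilde Y$ a plane through $x$. By Lemma \ref{padic}, there is an $i$ with $\|\tau_i\cdot(c\cdot\xi)\|>\|c\cdot\xi\|$. Apply Proposition \ref{system} to $cP$, $cx$ and $i$, and pull the resulting path back by $c$.

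We obtain a path in $P$ which stays in $Z$ until it crosses a seam $c^{-1}w$, where $w$ has type $i$. It then remains within $3r$ of this seam, and ends at least $r$ from it. All other seams are at least $4\rho$ from $c^{-1}w$. So the path ends at a deep point of the adjacent piece $Z'$, whose chart is $\tau_wc$. But
$$h(Z')=\|\tau_w\cdot(c\cdot\xi)\|=\|\tau_i\cdot(c\cdot\xi)\|>h(Z),$$
contradicting the choice of $Z$. Thus $N$ has no geodesic submanifolds. If $N$ is not orientable, we replace it by its orientation double cover.

It remains to distinguish the fields. The field generated by the adjoint traces of $\pi_1(N)$ is a commensurability invariant \cite{V}, and it is contained in $k$. If it were a proper subfield, it would be fixed by some nonidentity embedding of $k$. As $q$ is definite at that embedding, the adjoint traces would be bounded. This fails for the powers of any nontrivial element, so the field is $k$.
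\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
Apply Theorem \ref{main} to the forms $x_1^2+\dots+x_n^2-\sqrt d\,x_0^2$ over $\mQ(\sqrt d)$, for squarefree $d>1$. By Theorem \ref{ratner}, the orbit of every plane is dense in the space of planes. All the excluded manifolds and orbifolds have finite covers containing geodesic submanifolds.
\end{proof}

\section{Concluding remarks}

We close with some comments and open problems. The question of Lafont and Schmidt \cite{LS} has the strongest possible negative answer for our manifolds: in no finite cover is a nonzero class of degree $2,\dots,n-1$ a combination of totally geodesic cycles. This is not for lack of homology.

\begin{Prop}
The fundamental groups of the manifolds $N$ constructed above are virtually compact special. In particular, $N$ has finite covers with arbitrarily large $b_{n-1}$.
\end{Prop}

\begin{proof}
The group $\pi_1(N)$ acts cocompactly on the tree dual to the seams. The edge groups act cocompactly on narrow sets, so they are quasiconvex. A vertex group is conjugate to the stabilizer in $\G'$ of a component of the complement of the walls, and it acts cocompactly on the closure of this component. A geodesic which leaves the component can only return through the same wall, so the component is quasiconvex. The vertex groups are thus quasiconvex in $\G'$, and hence virtually compact special.

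Wise's quasiconvex hierarchy theorem \cite{W} now shows that $\pi_1(N)$ is virtually compact special. Since it is not virtually abelian, it virtually surjects onto a nonabelian free group \cite{AM}. The last assertion follows by Poincar\'e duality.
\end{proof}

Our obstruction to closing up a submanifold comes from the fact that $\pi_1(N)$ is unbounded at $\fp$. So the method says nothing about the following:

\begin{Question}
For $n\geq4$, is there a closed hyperbolic $n$--manifold without geodesic submanifolds whose adjoint traces are algebraic integers?
\end{Question}

We have also used compactness throughout, both of the manifold and of the walls.

\begin{Question}
For $n\geq4$, is there a noncompact hyperbolic $n$--manifold of finite volume with no finite volume totally geodesic submanifold of dimension $2,\dots,n-1$?
\end{Question}

\begin{Rmk}
(1) Although our manifolds cannot be cut along totally geodesic hypersurfaces, they are still assembled from pieces of arithmetic manifolds. In particular, $N$ has the same volume as an arithmetic manifold commensurable with $\mH^n/\G$.

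(2) The proof appeals repeatedly to compactness and separability, and we have no useful bound on this volume, even for $n=4$.
\end{Rmk}

\end{document}
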